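\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\def\p{\mathfrak{p}}
\def\m{\mathfrak{m}}
\def\D{\mathsf{D}}
\def\HH{\mathsf{H}}
\def\Z{\mathsf{Z}}
\def\M{\mathcal{M}}
\def\T{\mathcal{T}}
\def\X{\mathcal{X}}
\def\B{\mathbb{B}}
\def\one{\mathbf{1}}
\def\spc{\operatorname{\mathtt{Spc}}}
\def\spec{\operatorname{\mathsf{Spec}}}
\def\supp{\operatorname{\mathsf{supp}}}
\def\spp{\operatorname{\mathsf{Spp}}}
\def\fgmod{\operatorname{\mathsf{mod}}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\rad}[1]{\sqrt{\langle #1\rangle}}

\title[The Balmer spectra of unbounded derived categories]{The Balmer spectra of unbounded derived categories of noetherian rings}
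\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative noetherian ring which is local, or quasi-excellent of finite Krull dimension.
We classify the radical thick tensor ideals of the unbounded derived category $\D(R)$ of all $R$-modules, without assuming closure under coproducts.
They form a set, and they are described by families of closed subsets of the Berkovich spectrum of $R$.
We also determine the connected components of the Balmer spectrum of $\D(R)$, decide when it is noetherian, and give a valuative criterion for an arbitrary commutative $R$-algebra to be descendable.
\end{abstract}

\maketitle

\section{Introduction}

The basic invariant of tensor triangular geometry is the Balmer spectrum $\spc\T$, the space of prime thick tensor ideals of a tensor triangulated category $\T$.
Up to tensor powers, it records which objects can be built from which others by finitely many cones, direct summands and tensor products.

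\begin{thm}[Balmer \cite{B}]\label{balmer}
If $\T$ is essentially small, then taking supports identifies the radical thick tensor ideals of $\T$ with the Thomason subsets of $\spc\T$.
\end{thm}

A commutative noetherian ring $R$ gives three tensor triangulated categories
$$
\D^{\mathsf{perf}}(R)\subseteq\D^-(\fgmod R)\subseteq\D(R).
$$
The spectrum of the first is $\spec R$, by the theorem of Hopkins \cite{H} and Neeman \cite{N}.
For the second, Matsui and Takahashi \cite{MT} classified the thick tensor ideals generated by bounded complexes.
Matsui \cite{M} proved that $\spc\D^-(\fgmod R)$ is connected exactly when $\spec R$ is, and that it can be noetherian only when $\spec R$ is finite.
Sanders and Zhang \cite{SZ} computed this space for a discrete valuation ring; see Zhu \cite{Zhu} for further work on half-bounded categories.

This paper treats the third category, the unbounded derived category of all $R$-modules.
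Its thick tensor ideals that are closed under coproducts correspond to the subsets of $\spec R$ \cite{N}.
The others matter as well: for instance, an algebra is descendable in the sense of Mathew \cite{Mat} when the thick tensor ideal it generates contains $R$.
We know of no earlier description of them.
Since $\D(R)$ is not essentially small, it is not even clear that its prime ideals form a set.

In the three theorems below, $R$ is quasi-excellent of finite Krull dimension, or regular of finite Krull dimension, or essentially of finite type over a noetherian local ring.
Let $\M$ be the compact space of valuations $R\to[0,\infty]$.
We attach to each complex $X$ a family $\Phi(X)$ of closed subsets of $\M$.
Roughly speaking, a closed set belongs to $\Phi(X)$ if a single morphism from a perfect complex to $X$ stays far from zero at all of its points.
In Definition \ref{adm} we introduce \emph{admissible} families and a preorder $\preceq$ on families, with no reference to complexes.
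Let $\B(R)$ be the ordered set of equivalence classes of admissible families.

\begin{thm}[Theorem \ref{main}, Corollary \ref{class}]
For $X,Y\in\D(R)$, some tensor power of $X$ lies in the thick tensor ideal generated by $Y$ if and only if $\Phi(X)\preceq\Phi(Y)$.
The ordered set $\B(R)$ is a distributive lattice, and $\Phi$ induces a bijection
$$
\{\text{radical thick tensor ideals of }\D(R)\}\ \cong\ \{\text{ideals of }\B(R)\}.
$$
It identifies $\spc\D(R)$ with the space of prime ideals of $\B(R)$.
\end{thm}

For example, $\spc\D(\mathbb Z)$ is homeomorphic to $\spec(\mathbb Q\times\widehat{\mathbb Z})$ (Example \ref{dedekind}).
Already for $k[x,y]$, the family $\Phi(X)$ cannot be replaced by its union (Example \ref{plane}).
The two questions studied in \cite{M} have complete answers for $\D(R)$, and Neeman's classification reappears as the description of the clopen subsets.

\begin{thm}[Theorems \ref{conn}, \ref{noeth}]
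The space of connected components of $\spc\D(R)$ is the Stone--\v Cech compactification of the discrete set $\spec R$.
The space $\spc\D(R)$ is noetherian if and only if $\spec R$ is finite.
\end{thm}

Bhatt and Scholze \cite{BS} showed that $h$-covers of noetherian schemes are descendable.
For our rings the finite type hypothesis can be dropped, and the index of descendability is bounded.

\begin{thm}[Theorem \ref{desc}]
A commutative $R$-algebra $S$ is descendable if and only if every homomorphism from $R$ to a discrete valuation ring extends to $S$ after an extension of valuation rings.
In this case the index of $S$ is bounded in terms of $R$ alone.
\end{thm}

The proof that there is only a set of radical thick tensor ideals is quite general, and it applies to the category of all spectra (Theorem \ref{small}).
It uses the invariant behind Ohkawa's theorem on Bousfield classes \cite{O,DP}.
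Deducing a classification from a nilpotence theorem is the strategy of \cite{H,N}; here the exponent of nilpotence has to be uniform.
We obtain uniformity from a blow-up and Bhatt's derived direct summand theorem \cite{Bh}, and we reduce to regular rings by the method of Aoki \cite{A}.
Blow-ups and derived splittings play a similar role in the uniform Brian\c con--Skoda theorem of Ma, McDonald, R.G. and Schwede \cite{MMRS}.
We do not classify non-radical ideals.

Section 2 fixes notation and introduces $\M$ and $\B(R)$.
Section 3 contains the proofs and the examples.

\section{Preliminaries}

Throughout, $R$ is a nonzero commutative noetherian ring.
The symbol $\otimes$ denotes the tensor product of the triangulated category at hand, so it is derived in $\D(R)$.
The symbol $\otimes_R$ denotes the ordinary tensor product of modules.

From now on, $\T$ is the homotopy category of a compactly generated stable symmetric monoidal $\infty$-category whose tensor product preserves colimits and whose compact objects are the dualizable ones.
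Both $\D(R)$ and the category of spectra are of this form.
Every object is a directed colimit of compact objects, and $\operatorname{Hom}(P,-\otimes W)$ preserves such colimits when $P$ is compact.
Hence a morphism from a compact object to $X^{\otimes n}$ factors through $p^{\otimes n}$ for some $p:P\to X$ with $P$ compact.

\begin{dfn}
\begin{enumerate}[(1)]
\item
A \emph{thick tensor ideal} is a thick subcategory $\X$ with $\T\otimes\X\subseteq\X$.
Its \emph{radical} $\sqrt\X$ consists of the objects having a tensor power in $\X$, and $\X$ is \emph{radical} if $\X=\sqrt\X$.
We write $\gen Y$ for the thick tensor ideal generated by $Y$.
\item
A proper thick tensor ideal is \emph{prime} if its complement is closed under $\otimes$.
The primes form $\spc\T$.
The collections $\spp X$ of primes not containing $X$ are taken as a basis of closed sets.
\item
Put $\gen Y_0=0$.
Let $\gen Y_n$ consist of the direct summands of objects $X$ admitting an exact triangle $X'\to X\to Y\otimes W\to$ with $X'\in\gen Y_{n-1}$ and $W\in\T$.
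\item
A morphism $f:F\to X$ is \emph{phantom} if $fp=0$ for every $p:P\to F$ with $P$ compact.
\item
An \emph{element} of $X$ is a morphism $\one\to X$; in $\D(R)$ this is a class in $\HH^0(X)$.
A \emph{generalized element} of $X$ is an element of $P\otimes X$ for some compact $P$.
\end{enumerate}
\end{dfn}

\begin{rem}\label{basic}
\begin{enumerate}[(1)]
\item
The ideals $\rad X$ form a bounded distributive lattice, with join and meet induced by $\oplus$ and $\otimes$; see \cite{KP}.
Radical (resp.\ prime) thick tensor ideals correspond to ideals (resp.\ prime ideals) of this lattice.
If the lattice is a set, then Stone duality shows that $\spc\T$ is a spectral space, that $\rad X\mapsto\spp X$ identifies the lattice with the complements of the quasi-compact open sets, and that Theorem \ref{balmer} holds for $\T$.
\item
Each $\gen Y_n$ is closed under shifts, arbitrary direct sums, and tensoring with any object.
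An extension of an object of $\gen Y_a$ by one of $\gen Y_b$ lies in $\gen Y_{a+b}$, and $\gen Y=\bigcup_n\gen Y_n$.
If the cone of $q$ lies in $\gen Y_a$, then the cone of $q^{\otimes e}$ lies in $\gen Y_{ae}$.
\item
For compact $P$, morphisms $p:P\to X$ correspond to elements $p^\sharp$ of $P^\vee\otimes X$.
If $p:P\to\one$ and $x$ is an element, then $(xp)^\sharp=p^\sharp\otimes x$.
\item
If $\one\in\gen S_m$ and $f\otimes S=0$, then $f^{\otimes m}=0$; see \cite[Lemma 2.5]{MT}.
\end{enumerate}
\end{rem}

A commutative $R$-algebra $S$ is \emph{descendable} if $R\in\gen S$.
Equivalently, the fiber $\xi:F\to R$ of $R\to S$ satisfies $\xi^{\otimes n}=0$ for some $n$, and the least such $n$ is the \emph{index}.
Descendable homomorphisms are stable under composition and flat base change \cite{Mat,BS}.
Our results hold under the following condition.
\begin{enumerate}
\item[$(*)$]
$R$ has finite Krull dimension, and there is a descendable homomorphism $R\to R'$ to a regular noetherian ring of finite Krull dimension.
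\end{enumerate}

\begin{ex}
Regular rings of finite Krull dimension satisfy $(*)$ trivially.
So does every quasi-excellent ring of finite Krull dimension: Gabber's weak local uniformization theorem \cite{ILO} gives an $h$-cover by the spectrum of a regular ring, which is descendable by \cite[Proposition 11.25]{BS}; see \cite[Section 5]{A}.

Next let $R$ be essentially of finite type over a noetherian local ring $A$.
The tensor powers of $\widehat A/A$ are flat, so they have projective dimension at most $\dim A$ \cite{RG}.
For $A\to\widehat A$, the class $\xi^{\otimes n}\in\operatorname{Ext}^n_A((\widehat A/A)^{\otimes n},A)$ therefore vanishes when $n>\dim A$.
Thus $R\to R\otimes_A\widehat A$ is descendable.
Its target is excellent of finite dimension, so $R$ satisfies $(*)$.
\end{ex}

We turn to the space which carries the classification.

\begin{dfn}
\begin{enumerate}[(1)]
\item
Let $\M$ be the set of maps $v:R\to[0,\infty]$ with $v(0)=\infty$, $v(1)=0$, $v(ab)=v(a)+v(b)$ and $v(a+b)\ge\min\{v(a),v(b)\}$.
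It is closed in $[0,\infty]^R$, hence compact Hausdorff, and the positive real numbers act on it by multiplication.
This is the Berkovich spectrum of $R$ for the trivial norm \cite{Ber}.
\item
For $v\in\M$ let $\kappa(v)$ be the fraction field of $R/v^{-1}(\infty)$.
Extend $v$ to the group algebra $\kappa(v)[t^r\mid r\in\mathbb R]$ by $v(\sum a_rt^r)=\min_r\{v(a_r)+r\}$, and let $V_v$ be the resulting valuation ring of its fraction field.
Every nonzero element of $V_v$ is a unit times some $t^r$ with $r\geq0$.
For $c>0$, the substitution $t^r\mapsto t^{cr}$ is an $R$-algebra isomorphism $V_v\cong V_{cv}$.
\item
Put $A_v=V_v/(t)$, and $A_Z=\prod_{v\in Z}A_v$ for $Z\subseteq\M$.
For $n\ge1$, put
$$
E_n=\{(v,w)\in\M\times\M\mid t^a\otimes t^a\ne0\text{ in }A_v\otimes_RA_w\text{ for all }0\le a<1/n\}.
$$
\end{enumerate}
\end{dfn}

The relations $E_1\subseteq E_2\subseteq\cdots$ are symmetric.
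Lemma \ref{coarse} will show that they are closed and generate a coarse structure in the sense of \cite{Roe}.

\begin{dfn}\label{adm}
A \emph{family} is a collection of closed subsets of $\M$ which contains $\emptyset$ and is stable under finite unions and passage to closed subsets.
Let $\Phi,\Psi$ be families.
\begin{enumerate}[(1)]
\item
The family $\Phi*\Psi$ consists of the closed sets $Z$ for which there is $Z'\in\Phi$ such that every closed subset of $Z$ disjoint from $Z'$ belongs to $\Psi$.
Put $\Phi^0=\{\emptyset\}$ and $\Phi^n=\Phi*\Phi^{n-1}$.
\item
For a closed relation $E$ on $\M$, put $EZ=\{w\mid(v,w)\in E\text{ for some }v\in Z\}$.
The family $E\Phi$ consists of the closed subsets of the sets $EZ$ with $Z\in\Phi$.
\item
We write $\Phi\preceq\Psi$ if $\Phi\subseteq(E_n\Psi)^n$ for some $n\geq1$.
We write $\Phi\sim\Psi$ if $\Phi\preceq\Psi$ and $\Psi\preceq\Phi$.
\item
The family $\Phi$ is \emph{admissible} if each $Z\in\Phi$ carries a lower semicontinuous function $h:Z\to[0,1]$ such that $[1,c]\cdot C\in\Phi$ for every $c\ge1$ and every nonempty closed $C\subseteq Z$ with $\sup_Ch-\inf_Ch<1/c$.
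\item
We denote by $\B(R)$ the set of admissible families modulo $\sim$, ordered by $\preceq$.
\end{enumerate}
\end{dfn}

The operation $*$ is modeled on Gabriel's product of linear topologies.
If $\Phi$ is the family of finite sets, then $\Phi^n$ consists of the closed sets whose $n$-th Cantor--Bendixson derivative is empty.
Admissibility is a weak form of stability under the maps $v\mapsto cv$ with $c\ge1$.

\begin{lem}\label{formal}
For families $\Phi,\Psi$ and a closed relation $E$, one has
$$
\Phi^a*\Phi^b\subseteq\Phi^{a+b},\qquad(\Phi^a)^b\subseteq\Phi^{ab},\qquad E(\Phi*\Psi)\subseteq E\Phi*E\Psi.
$$
\end{lem}

\begin{proof}
The first two inclusions follow by induction from $(\Phi*\Psi)*\Theta\subseteq\Phi*(\Psi*\Theta)$.
To prove this, let $Z\in(\Phi*\Psi)*\Theta$ be witnessed by $Z'\in\Phi*\Psi$, and let $Z'$ be witnessed by $Z''\in\Phi$.
If $C\subseteq Z$ is closed and disjoint from $Z''$, then $C\cap Z'\in\Psi$, and this set witnesses $C\in\Psi*\Theta$.

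For the third, let $Z\in\Phi*\Psi$ be witnessed by $Z'$, and let $C\subseteq EZ$ be closed and disjoint from $EZ'$.
The set $C'$ of points of $Z$ related to some point of $C$ is closed by compactness, and it is disjoint from $Z'$.
Hence $C'\in\Psi$ and $C\subseteq EC'$.
\end{proof}

\section{Main theorems}

We first settle the question of size and prove a nilpotence statement.
We then give the classification, and finally study connectedness and noetherianity.

\subsection{Smallness}

\begin{thm}\label{small}
Suppose that there is $e\ge1$ such that $f^{\otimes e}=0$ for every phantom morphism $f$ in $\T$.
Then the radical thick tensor ideals of $\T$ form a set.
\end{thm}

For spectra the hypothesis holds with $e=2$, since the composite of two phantom maps is zero \cite{CS}.
For $\D(R)$ it is verified in Proposition \ref{nil}.
We keep the hypothesis and fix an object $Y$ until the end of this subsection.

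Call a morphism $f$ \emph{$n$-negligible} if $f^{\otimes n}$ factors through an object of $\gen Y_n$.
This condition weakens as $n$ grows.
A morphism $p$ with compact source is $n$-negligible if and only if $p^\sharp$ is.

\begin{lem}\label{negl}
\begin{enumerate}[\rm(1)]
\item
Let $f:F\to X$ be such that $fp$ is $n$-negligible for every $p:P\to F$ with $P$ compact.
Then $f$ is $ne$-negligible.
\item
If all generalized elements of $X$ are $n$-negligible for one $n$, then $X\in\rad Y$.
\item
Let $x$ be an element of any object and $y$ a generalized element of $Y$.
Suppose that $u\otimes x$ is $n$-negligible for every element $u$ of a compact object with $u\otimes y=0$.
Then $x$ is $2ne$-negligible.
\end{enumerate}
\end{lem}

\begin{proof}
(1)
Up to isomorphism the morphisms $p$ form a set.
Factor each $(fp)^{\otimes n}$ through some $W_p\in\gen Y_n$, and complete to a triangle $\bigoplus_pW_p\to X^{\otimes n}\xrightarrow{q}X'\to$.
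Every morphism from a compact object to $F^{\otimes n}$ factors through some $p^{\otimes n}$, so $qf^{\otimes n}$ is phantom.
Hence $q^{\otimes e}f^{\otimes ne}=0$.
Thus $f^{\otimes ne}$ factors through the fiber of $q^{\otimes e}$, which lies in $\gen Y_{ne}$.

(2)
Apply (1) to the identity of $X$.

(3)
Let $\xi:F\to\one$ be the fiber of $y$.
For $p:P\to F$ with $P$ compact, the element $u=(\xi p)^\sharp$ satisfies $u\otimes y=0$, so $x\xi p$ is $n$-negligible.
By (1), the composite $x^{\otimes ne}\xi^{\otimes ne}$ factors through some $W\in\gen Y_{ne}$.
Then $x^{\otimes ne}$ factors through the homotopy pushout of $\one\leftarrow F^{\otimes ne}\to W$.
This pushout is an extension of the cone of $\xi^{\otimes ne}$ by $W$, so it lies in $\gen Y_{2ne}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $U$ be the set of isomorphism classes of elements of compact objects.
For an element $x$ put $x^\perp=\{u\in U\mid u\otimes x=0\}$.
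Let $O(X)$ be the set of all $x^\perp$, where $x$ runs through the generalized elements of $X$.
If $O(X)\subseteq O(Y)$, then every generalized element of $X$ is $2e$-negligible by Lemma \ref{negl}(3), and $X\in\rad Y$ by Lemma \ref{negl}(2).
So $\rad X$ depends only on $O(X)$, which is a set of subsets of $U$.
We conclude by Remark \ref{basic}(1).
\end{proof}

\subsection{Nilpotence and descendability}

In the rest of the paper we assume that $R$ satisfies $(*)$.
An \emph{extension} of valuation rings is an injective local homomorphism; it is faithfully flat.

\begin{thm}\label{desc}
The following are equivalent for a commutative $R$-algebra $S$.
\begin{enumerate}[\rm(1)]
\item
$S$ is descendable.
\item
For every homomorphism $R\to V$ to a discrete valuation ring, there are an extension of valuation rings $V\to W$ and an $R$-algebra homomorphism $S\to W$.
\end{enumerate}
When they hold, the index of $S$ is bounded by a number depending only on $R$.
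\end{thm}

This theorem and the classification both rest on the next proposition.

\begin{prop}\label{nil}
There is $e\ge1$, depending only on $R$, such that the following hold.
\begin{enumerate}[\rm(1)]
\item
$f^{\otimes e}=0$ for every phantom morphism $f$ in $\D(R)$.
\item
Let $z$ be an element of a perfect complex $Q$ which vanishes in $\HH^0(Q\otimes V)$ for every homomorphism $R\to V$ to a discrete valuation ring.
Then $z^{\otimes e}=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $R'$ as in $(*)$, with $d=\dim R'$ and $R\in\gen{R'}_m$.
We show that the $(d+1)$-st tensor powers of $f$ and $z$ vanish after base change to $R'$.
Then $e=m(d+1)$ works by Remark \ref{basic}(4).

(1)
The morphism $f\otimes W$ is zero on cohomology for perfect $W$, and hence for all $W$.
So $f^{\otimes(d+1)}\otimes R'$ is a composite of $d+1$ morphisms in $\D(R')$ which are zero on cohomology.
Such a composite vanishes because $R'$ has global dimension $d$; see \cite[Section 8]{C}.

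(2)
The hypothesis is stable under base change, and $R'$ is a finite product of domains.
So we may assume that $R$ is a regular domain of dimension at most $d$, and we must prove $z^{\otimes(d+1)}=0$.
Represent $Q$ by a bounded complex of finitely generated projective modules, and put $M=\operatorname{Coker}(Q^{-1}\to Q^0)$.
For any $R$-algebra $S$, the map $\HH^0(Q\otimes S)\to M\otimes_RS$ is injective.
Present $M$ by a matrix $D$ of rank $r$, and represent $z$ by a column.
Let $K$ be the fraction field of $R$.
The hypothesis for $R\to K[[s]]$ shows that $(D\,|\,z)$ also has rank $r$.
If $r=0$ then $z=0$, so let $r>0$.

Let $I\subseteq I'$ be the ideals of $r$-minors of $D$ and of $(D\,|\,z)$, and let $\pi:\mathcal Y\to\spec R$ be the blow-up of $I'$.
Each local ring $\mathcal O$ of $\mathcal Y$ is dominated by a discrete valuation ring $V$, and $IV=I'V$ by hypothesis.
Since $I'\mathcal O$ is invertible, it follows that $I\mathcal O=I'\mathcal O$, and this ideal is generated by a single $r$-minor of $D$.
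By Cramer's rule, $z$ is an $\mathcal O$-linear combination of the corresponding columns of $D$.
Hence $z$ is zero as a section of the sheaf $\pi^*M$, and $z$ vanishes in $\HH^0(Q\otimes\mathcal O_{\mathcal Y}(U))$ for every affine open $U\subseteq\mathcal Y$.

The scheme $\mathcal Y$ has dimension at most $d$, and each finite subset of it lies in an affine open set.
Choosing an affine open $U_i$ containing the generic points of the complement of $U_0\cup\dots\cup U_{i-1}$, we get a cover $U_0,\dots,U_d$.
Let $G_i$ be the fiber of $\mathcal O_{\mathcal Y}\to\mathbf Rj_{i*}\mathcal O_{U_i}$, where $j_i$ is the inclusion.
The morphism $\mathbf L\pi^*z$ factors through $G_i\otimes\mathbf L\pi^*Q$ for each $i$.
Moreover $G_0\otimes\dots\otimes G_d=0$, since it vanishes on each $U_i$.
Therefore $z^{\otimes(d+1)}$ vanishes in
$$
\HH^0(\mathcal Y,\mathbf L\pi^*Q^{\otimes(d+1)})=\HH^0(Q^{\otimes(d+1)}\otimes\mathbf R\Gamma(\mathcal Y,\mathcal O_{\mathcal Y})).
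$$
Since $R$ is regular and $\pi$ is proper and surjective, $R\to\mathbf R\Gamma(\mathcal Y,\mathcal O_{\mathcal Y})$ is a split monomorphism in $\D(R)$ by \cite[Theorem 1.2]{Bh}.
Thus $z^{\otimes(d+1)}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{desc}]
Assume (2), and let $\xi:F\to R$ be the fiber of $R\to S$.
For $p:P\to F$ with $P$ perfect, the element $(\xi p)^\sharp$ vanishes after base change to $S$.
By (2) and faithful flatness, it vanishes over every discrete valuation ring.
Hence $(\xi p)^{\otimes e}=0$.
Lemma \ref{negl}(1) with $Y=0$ gives $\xi^{\otimes e^2}=0$.

Assume (1), say $R\in\gen S_m$.
Let $\varpi$ be a uniformizer of $V$, put $B=S\otimes_RV$, and let $B'$ be $B$ modulo its $\varpi$-power torsion.
Suppose that $\varpi B'=B'$.
Then $\varpi^a\in\varpi^{a+1}B$ for some $a$, so $\varpi^a\in\varpi^nB$ for all $n$.
The element $\varpi^a$ of $V/(\varpi^n)$ thus vanishes after base change to $S$.
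By Remark \ref{basic}(4) we get $\varpi^{am}\in\varpi^nV$ for all $n$, which is absurd.
So $B'$ has a prime ideal $\mathfrak P$ containing $\varpi$.
A minimal prime $\mathfrak Q\subseteq\mathfrak P$ contracts to zero in $V$, because $B'$ is flat.
Any valuation ring dominating $(B'/\mathfrak Q)_{\mathfrak P}$ serves as $W$.
\end{proof}

\subsection{Classification}

We now define the invariant.

\begin{dfn}
Let $\alpha\ge0$ and $\beta>0$ be real numbers.
\begin{enumerate}[(1)]
\item
An element $x$ of a $V_v$-module $M$ is \emph{$(\alpha,\beta)$-large} if $t^ax\notin t^{\alpha+\beta}M$ for all $0\le a<\beta$.
\item
For an element $x$ of $X\in\D(R)$, let $\Z_{\alpha,\beta}(x)$ be the set of $v\in\M$ such that $x$ is $(\alpha,\beta)$-large in $\HH^0(X\otimes V_v)$.
Equivalently, $t^ax\ne0$ in $\HH^0(X\otimes V_v/(t^{\alpha+\beta}))$ for all $0\le a<\beta$.
\item
Let $\Phi_{\alpha,\beta}(X)$ consist of the closed subsets of $\M$ contained in $\Z_{\alpha,\beta}(x)$ for some generalized element $x$ of $X$.
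Put $\Phi(X)=\Phi_{1,1}(X)$.
\end{enumerate}
\end{dfn}

\begin{thm}\label{main}
\begin{enumerate}[\rm(1)]
\item
For $X,Y\in\D(R)$, one has $X\in\rad Y$ if and only if $\Phi(X)\preceq\Phi(Y)$.
\item
Each $\Phi(X)$ is an admissible family.
Each admissible family is equivalent to $\Phi(L)$ for some $R$-module $L$.
\end{enumerate}
\end{thm}

We prepare several lemmata for the proof, starting with linear algebra over $V=V_v$.
A finitely presented $V$-module $M$ is a finite direct sum of modules $V/(t^{r_i})$ with $0<r_i\le\infty$, where $t^\infty=0$.
A perfect complex over $V$ is the direct sum of its shifted cohomology modules, which are finitely presented.
Given $x\in M$, choose a decomposition in which the nonzero coordinates of $x$ are $t^{s_i}$ with $s_i<r_i$.
Call the pairs $(s_i,r_i-s_i)$ the \emph{bars} of $x$.
Inspecting coordinates, we find:
\begin{equation}\label{bars}
\begin{aligned}
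x\text{ is $(\alpha,\beta)$-large}
&\iff\text{some bar $(s,o)$ has $s\le\alpha$ and $o\ge\beta$}\\
&\iff\text{some $V$-linear map $M\to V/(t^{\alpha+\beta})$ sends $x$ to $t^\alpha$.}
\end{aligned}
\end{equation}
Furthermore,
\begin{equation}\label{short}
\text{if $o\le(k-1)s$ for every bar $(s,o)$, then $x^{\otimes k}=0$ in $M\otimes_V\dots\otimes_VM$.}
\end{equation}
Indeed, if $s_i$ is the least of $s_{i_1},\dots,s_{i_k}$, then their sum is at least $ks_i\ge r_i$.

\begin{lem}\label{Z}
Let $x,y$ be elements of $X,Y\in\D(R)$, and abbreviate $\Z=\Z_{\alpha,\beta}$.
\begin{enumerate}[\rm(1)]
\item
One has $\Z(fx)\subseteq\Z(x)$ for any morphism $f$ with source $X$, and $\Z((x,y))=\Z(x)\cup\Z(y)$ for the element $(x,y)$ of $X\oplus Y$.
If $(X,x)$ is a directed colimit of pairs $(X_\lambda,x_\lambda)$, then $\Z(x)=\bigcap_\lambda\Z(x_\lambda)$.
Also $c\cdot\Z_{\alpha,\beta}(x)=\Z_{c\alpha,c\beta}(x)$ for $c>0$.
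\item
If a morphism $X\to V_v/(t^{\alpha+\beta})$ sends $x$ to $t^\alpha$, then $v\in\Z(x)$.
The converse holds if $X$ is a perfect complex or a finitely generated module.
\item
The set $\Z_{\alpha,\beta}(x)$ is closed, increases with $\alpha$, decreases with $\beta$, and equals $\bigcap_{\alpha'>\alpha}\Z_{\alpha',\beta}(x)$.
If $X$ is a finitely generated module and $0<\eta<\beta$, then $\Z_{\alpha+\eta,\beta-\eta}(x)$ is a neighborhood of $\Z_{\alpha,\beta}(x)$.
\item
If a closed set $C$ misses $\Z(x)$, then $x$ is the image of an element $q$ of a perfect complex such that $C$ misses $\Z(q)$.
\item
One has $\Z(x\otimes y)\subseteq\Z(x)\cap\Z(y)$.
If $\gamma=\min\{\beta-\alpha',\beta'-\alpha\}>0$, then
$$
\Z_{\alpha,\beta}(x)\cap\Z_{\alpha',\beta'}(y)\subseteq\Z_{\alpha+\alpha',\gamma}(x\otimes y).
$$
\end{enumerate}
In particular, $\Phi_{\alpha,\beta}(X)$ is a family.
\end{lem}

\begin{proof}
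Part (1) is immediate from the definition.
Part (2) follows from \eqref{bars} and the adjunction between $\D(R)$ and $\D(V_v)$.

For (3), by (1) we may assume that $X$ is perfect or a finitely generated module.
The statements on varying $\alpha$ and $\beta$ then follow from \eqref{bars}.
For the topological statements, replace a perfect complex $Q$ by $\operatorname{Coker}(Q^{-1}\to Q^0)$, which does not change $\Z(x)$.
So let $X$ be a module presented by a matrix $D$ with $m$ rows, and put $b=\alpha+\beta$.
The zeroth Fitting ideal of $X\otimes_RV_v/(t^b)$ has value
$$
\ell_X(v)=\min_{0\le j\le m}\{v(I_j(D))+(m-j)b\},
$$
where $v(I_j(D))$ is the least value of a $j$-minor.
This is a continuous real function of $v$.
Zeroth Fitting ideals are multiplicative on short exact sequences of finitely presented torsion $V_v$-modules, as these have square presentations.
Hence the annihilator of $x$ in $X\otimes_RV_v/(t^b)$ is generated by $t^{o(v)}$, where $o=\ell_X-\ell_{X/Rx}$ is continuous.
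It remains to note that $\Z_{\alpha+\eta,\beta-\eta}(x)=\{o\ge\beta-\eta\}$ for $0\le\eta<\beta$.

Part (4) follows from (1), (3) and the compactness of $C$.

The first statement of (5) is a case of (1).
For the second, by (1) we may assume that $X$ and $Y$ are perfect.
Tensor the two morphisms given by (2), and compose with the multiplication into $V_v/(t^{\alpha+\beta},t^{\alpha'+\beta'})=V_v/(t^{\alpha+\alpha'+\gamma})$.
The result sends $x\otimes y$ to $t^{\alpha+\alpha'}$.
\end{proof}

\begin{lem}\label{coarse}
\begin{enumerate}[\rm(1)]
\item
Let $u$ be an element of an $R$-module $N$ with $t^a\otimes u=0$ in $A_v\otimes_RN$, and let $a'>a$.
Then $t^{a'}\otimes u=0$ in $A_O\otimes_RN$ for some neighborhood $O$ of $v$.
\item
The relation $E_n$ is closed, it contains $(v,cv)$ for $1\le c\le n-1$, and $E_n\circ E_n\subseteq E_{8n^2}$.
\item
The relation $\preceq$ is a preorder, and $c\cdot\Phi\sim\Phi$ for $c>0$.
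If $\Phi\preceq\Psi$ and $\Phi'\preceq\Psi$, then $\Phi*\Phi'\preceq\Psi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1)
We may assume $a'<1$.
There is a finitely generated $R$-submodule $M\subseteq A_v$ containing $x=t^a$ such that $x\otimes u=0$ in $M\otimes_RN$.
Regard $x$ as an element of $M$.
By Lemma \ref{Z}, we have $v\in\Z_{a,1-a}(x)$, so $O=\Z_{a',1-a'}(x)$ is a neighborhood of $v$.
For each $w\in O$ there is a homomorphism $M\to A_w$ sending $x$ to $t^{a'}$.
Together they give a homomorphism $M\to A_O$ sending $x$ to $t^{a'}$.

(2)
Suppose that $t^a\otimes t^a=0$ in $A_v\otimes_RA_w$, and let $a<a'<1/n$.
Applying (1) once to each factor, we get $t^{a'}\otimes t^{a'}=0$ in $A_O\otimes_RA_{O'}$ for neighborhoods $O$ of $v$ and $O'$ of $w$.
So $E_n$ is closed.

For $c\ge1$, multiplication gives a map $A_v\otimes_RA_{cv}\to A_{cv}$ sending $t^a\otimes t^a$ to $t^{(c+1)a}$.
This proves the second assertion.

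For the third, let $(v_1,v),(v,v_2)\in E_n$ and $a<1/(8n^2)$.
Put $\epsilon=1/(2n)$, and let $x_i=t^a\in A_{v_i}$.
Suppose that $v\notin\Z_{\epsilon/2,\epsilon}(x_i)$.
In the ring $A_{v_i}\otimes_RV_v$, with $t$ acting through $V_v$, we then have $t^\epsilon x_i=t^\epsilon\cdot t^{\epsilon/2}b$ for some $b$.
Iterating gives $t^\epsilon x_i^{4n}=t^{\epsilon+1}b^{4n}$.
As $4na<\epsilon$, this forces $t^\epsilon\otimes t^\epsilon=0$ in $A_{v_i}\otimes_RA_v$, a contradiction.
So $v\in\Z_{\epsilon/2,\epsilon}(x_i)$ for $i=1,2$, and $x_1\otimes x_2\ne0$ by Lemma \ref{Z}(5).

(3)
This follows from (2) and Lemma \ref{formal}.
\end{proof}

The next lemma shows that the parameters $\alpha$ and $\beta$ are immaterial.

\begin{lem}\label{refine}
Let $X\in\D(R)$.
Then $\Phi(X)$ is admissible, and $\Phi_{k\alpha,1}(X)\subseteq\Phi_{\alpha,1}(X)^k$ for $\alpha>0$ and integers $k\ge1$.
Moreover, $\Phi_{\alpha,\beta}(X)\sim\Phi(X)$ for all $\alpha,\beta>0$.
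\end{lem}

\begin{proof}
Let $x$ be an element of $X'=P\otimes X$ with $P$ perfect.
Put
$$
h(v)=\inf\{\alpha\ge0\mid v\in\Z_{\alpha,1}(x)\}.
$$
By Lemma \ref{Z}(3), we have $\{h\le\alpha\}=\Z_{\alpha,1}(x)$, and $h$ is lower semicontinuous.

\begin{claim*}
If $s<s'$ are real numbers and $C$ is a nonempty closed set on which $s<h\le s'$, then $C\in\Phi_{s'-s,1}(X)$.
\end{claim*}

This is clear if $s<0$, so let $s\ge0$.
By Lemma \ref{Z}(4), we can write $x=\varphi q$ with $\varphi:Q\to X'$, where $Q$ is perfect and $C\cap\Z_{s,1}(q)=\emptyset$.
We show that $C\subseteq\Z_{s'-s,1}(\varphi^\sharp)$.
Let $v\in C$ and put $M=\HH^0(X'\otimes V_v)$.
There are $a<1$ and $m\in\HH^0(Q\otimes V_v)$ with $t^aq=t^{1+s}m$.
Evaluation at $m$ is a $V_v$-linear map $\HH^0(Q^\vee\otimes X'\otimes V_v)\to M$ sending $\varphi^\sharp$ to $\varphi(m)$.
If $v\notin\Z_{s'-s,1}(\varphi^\sharp)$, then $t\varphi(m)\in t^{1+s'-s}M$, and therefore
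$$
t^ax=t^{1+s}\varphi(m)\in t^{1+s'}M.
$$
This contradicts $h(v)\le s'$, and the claim is proved.

Let $Z\subseteq\Z_{1,1}(x)$ be closed, so that $h$ maps $Z$ to $[0,1]$.
Let $C\subseteq Z$ be nonempty and closed with $\sup_Ch-\inf_Ch<1/c$.
By the claim, $C\subseteq\Z_{1/c,1}(y)$ for a generalized element $y$ of $X$.
For $1\le c'\le c$ we get $c'\cdot C\subseteq\Z_{c'/c,c'}(y)\subseteq\Z_{1,1}(y)$.
Hence $\Phi(X)$ is admissible.

By the claim and induction on $j<k$, every closed set on which $(k-j)\alpha<h\le k\alpha$ lies in $\Phi_{\alpha,1}(X)^j$; the witness is its intersection with $\{h\le(k-j+1)\alpha\}$.
Using the witness $\Z_{\alpha,1}(x)$ for the last step, we get $\Z_{k\alpha,1}(x)\in\Phi_{\alpha,1}(X)^k$.
So all the families $\Phi_{\alpha,1}(X)$ with $\alpha>0$ are equivalent.
Finally, $\Phi_{\alpha,\beta}(X)=\beta\cdot\Phi_{\alpha/\beta,1}(X)$.
\end{proof}

\begin{lem}\label{nec}
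For any family $\Psi$, the complexes $X$ with $\Phi(X)\preceq\Psi$ form a radical thick tensor ideal.
\end{lem}

\begin{proof}
Closure under shifts and direct summands is clear.
A generalized element of $X\otimes W$ is the image of one of $X\otimes Q$ for some perfect $Q$, so $\Phi(X\otimes W)\subseteq\Phi(X)$.
By Lemma \ref{Z}(5) we have $\Phi_{1/2,2}(X)\subseteq\Phi(X\otimes X)$, and hence $\Phi(X)\preceq\Phi(X\otimes X)$.
By Lemmata \ref{coarse}(3) and \ref{refine}, it remains to prove that an exact triangle $X'\to X\to X''\to$ gives
$$
\Phi_{1/2,2}(X)\subseteq\Phi(X'')*\Phi_{3/2,1/2}(X').
$$

After tensoring the triangle with a perfect complex, we may consider an element $x$ of $X$.
Let $x''$ be its image in $X''$, and let $C\subseteq\Z_{1/2,2}(x)$ be a closed set missing $\Z_{1,1}(x'')$.
By Lemma \ref{Z}(4), $x''$ is the image of some $q:R\to Q$ with $Q$ perfect and $C\cap\Z_{1,1}(q)=\emptyset$.
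Form a triangle
$$
Q^\vee\xrightarrow{q^\vee}R\xrightarrow{u}P\to.
$$
An element $z$ of any complex factors through $u$ if and only if $q\otimes z=0$.
In particular $q\otimes u=0$, so $x''\otimes u=0$.
Hence $x\otimes u$ is the image of an element $x'$ of $X'\otimes P$.

Let $v\in C$.
For some $a<1$, the element $z=t^a$ of $V_v/(t^2)$ satisfies $q\otimes z=0$.
So $z$ factors through $u$, and $v\in\Z_{a,2-a}(u)\subseteq\Z_{1,1}(u)$.
Lemma \ref{Z} now gives $v\in\Z_{3/2,1/2}(x\otimes u)\subseteq\Z_{3/2,1/2}(x')$.
Thus $C\in\Phi_{3/2,1/2}(X')$.
\end{proof}

\begin{lem}\label{empty}
For each $\epsilon>0$ there is $N$ such that every element $x$ of a complex with $\Z_{\epsilon,1}(x)=\emptyset$ satisfies $x^{\otimes N}=0$.
\end{lem}

\begin{proof}
By Lemma \ref{Z}(4), we may assume that $x$ is an element of a perfect complex $Q$.
Fix an integer $k\ge1+1/\epsilon$.
Let $v\in\M$, and let $(s,o)$ be a bar of $x$ in $\HH^0(Q\otimes V_v)$.
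At $cv$ it becomes the bar $(cs,co)$, so by \eqref{bars} there is no $c>0$ with $cs\le\epsilon$ and $co\ge1$.
Hence $o<s/\epsilon$.
By \eqref{short}, the element $x^{\otimes k}$ vanishes over every $V_v$.

A homomorphism $R\to V$ to a discrete valuation ring induces some $v\in\M$, and both $V$ and $V_v$ are faithfully flat over the valuation ring of $\kappa(v)$.
So $x^{\otimes k}$ vanishes over $V$, and $x^{\otimes ke}=0$ by Proposition \ref{nil}(2).
\end{proof}

\begin{lem}\label{suff}
If $\Phi(X)\preceq\Phi(Y)$, then $X\in\rad Y$.
\end{lem}

\begin{proof}
Suppose that $\Phi(X)\subseteq(E_n\Phi(Y))^n$.
Put $\epsilon=1/(2n)$, $\Z=\Z_{\epsilon,1}$ and $\Psi=E_n\Phi_{\epsilon,1}(Y)$.
By Lemmata \ref{formal} and \ref{refine}, we have $\Phi(X)\subseteq\Psi^{2n^2}$.
Every generalized element $x$ of $X$ thus satisfies $\Z(x)\in\Psi^{2n^2}$.
In view of Lemma \ref{negl}(2), it is enough to prove the following, where negligibility refers to $Y$.

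\begin{claim*}
For each $j\ge0$ there is $N_j$ such that every element $x$ of any complex with $\Z(x)\in\Psi^j$ is $N_j$-negligible.
\end{claim*}

The case $j=0$ is Lemma \ref{empty}.
Let $j>0$ and $\Z(x)\in\Psi^j$.
There is a generalized element $y$ of $Y$ such that every closed subset of $\Z(x)$ missing $E_n\Z(y)$ lies in $\Psi^{j-1}$.
Let $u$ be an element of a perfect complex with $u\otimes y=0$.
Then $y$ is the image of an element $q$ of a perfect complex with $u\otimes q=0$.

Let $v\in\Z(y)\subseteq\Z(q)$ and $w\in\Z(u)$.
By Lemma \ref{Z}(2), there are morphisms to $A_v$ and to $A_w$ sending $q$ and $u$ to $t^\epsilon$.
Hence $t^\epsilon\otimes t^\epsilon=0$ in $A_v\otimes_RA_w$, and $(v,w)\notin E_n$.
This shows that $\Z(u)$ misses $E_n\Z(y)$.
Since $\Z(u\otimes x)\subseteq\Z(u)\cap\Z(x)$, we get $\Z(u\otimes x)\in\Psi^{j-1}$, so $u\otimes x$ is $N_{j-1}$-negligible.
By Lemma \ref{negl}(3), we can take $N_j=2eN_{j-1}$.
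\end{proof}

It remains to realize the admissible families.
For this we need one more fact about the relations $E_n$.

\begin{lem}\label{scale}
Let $0<\delta\le1$, and suppose that $t^{\delta/2}\otimes t^{1/4}\ne0$ in $A_v\otimes_RA_w$.
Then $(cv,w)\in E_{12}$ for some $c\in[1,1/\delta]$.
\end{lem}

\begin{proof}
Consider the $V_v$-algebra $B=V_v\otimes_RA_w$ and its element $u=1\otimes t^{1/12}$.
Suppose that $u$ is $(\sigma,\sigma)$-large for some $\sigma\in[\delta/2,1/2]$, and put $c=1/(2\sigma)$.
Since $A_{cv}\cong V_v/(t^{2\sigma})$, we get $t^a\otimes t^{1/12}\ne0$ in $A_{cv}\otimes_RA_w$ for all $a<1/2$, and we are done.

Otherwise, for each $\sigma\in[\delta/2,1/2]$ there is a relation $t^au\in t^{2\sigma}B$ with $a<\sigma$.
Such a relation also shows that $u$ is not $(\sigma',\sigma')$-large for all $\sigma'$ near $\sigma$, so finitely many relations suffice.
Hence $u$ is the image of an element of a finitely presented $V_v$-module which is not $(\sigma,\sigma)$-large for any $\sigma\in[\delta/2,1/2]$.
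By \eqref{bars}, each bar $(s,o)$ of that element satisfies $o<s$, or $o<\delta/2$, or $s>1/2$.
Sort its coordinates accordingly.
Using \eqref{short}, we get $u=u_0+u_1+u_2$ in $B$ with
$$
u_0^2=0,\qquad t^{\delta/2}u_1=0,\qquad u_2^2\in tB.
$$
Then $t^{\delta/2}u^3\in tB$, contrary to the hypothesis.
\end{proof}

\begin{lem}\label{real}
For every admissible family $\Psi$ there is an $R$-module $L$ with $\Phi(L)\sim\Psi$.
\end{lem}

\begin{proof}
Let $Z\in\Psi$ be nonempty, and take $h:Z\to[0,1]$ as in Definition \ref{adm}.
Let $G$ be the set of continuous functions $g$ on $Z$ with $-1/4\le g<h/4$ everywhere.
It is closed under finite maxima, and its pointwise supremum is $h/4$ because $h$ is lower semicontinuous.
Put
$$
L_Z=\varinjlim_{g\in G}A_Z,
$$
where the transition map for $g\le g'$ is multiplication by $t^{g'-g}=(t^{g'(v)-g(v)})_{v\in Z}$.
Let $L$ be the direct sum of the $L_Z$, and write $\Z=\Z_{1/2,1/2}$.

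The element $1$ at the stage $g=-1/4$ becomes $t^{g'+1/4}$ at the stage $g'$, and $g'+1/4<1/2$.
By Lemma \ref{Z}(1) and (2), its image $x$ in $L_Z$ satisfies $Z\subseteq\Z(x)$.
Hence $\Psi\subseteq\Phi_{1/2,1/2}(L)$.

Conversely, let $x$ be any generalized element of $L_Z$.
We shall find $T\in\Psi$ with $\Z(x)\subseteq E_{12}E_{17}T$.
A generalized element of $L$ has only finitely many nonzero components, so this will give $\Phi_{1/2,1/2}(L)\preceq\Psi$ and finish the proof.

Let $x$ come from $\HH^0(P\otimes A_Z)$ at the stage $g$, and put $\delta=h/4-g$.
This function is lower semicontinuous with values in $(0,1/2]$, so it has a minimum $\delta_0>0$.
Let $w\in\Z(x)$.
The group $\HH^0(P\otimes A_Z\otimes A_w)$ is a module over $A_Z\otimes_RA_w$, and $t^{1/4}x\ne0$ in $\HH^0(P\otimes L_Z\otimes A_w)$.
Therefore
\begin{equation}\label{nonzero}
t^{g'-g}\otimes t^{1/4}\ne0\ \text{ in }A_Z\otimes_RA_w\quad\text{for all }g'\ge g\text{ in }G.
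\end{equation}

We claim that $t^{\delta(v)/2}\otimes t^{1/4}\ne0$ in $A_v\otimes_RA_w$ for some $v\in Z$.
Suppose not.
By Lemma \ref{coarse}(1), each $v\in Z$ has a neighborhood $O_v$ in $Z$ with $t^{2\delta(v)/3}\otimes t^{1/4}=0$ in $A_{O_v}\otimes_RA_w$.
After shrinking $O_v$, we find $g_v\ge g$ in $G$ with $g_v-g>2\delta(v)/3$ on $O_v$.
Cover $Z$ by finitely many $O_v$, and let $g'$ be the maximum of the corresponding $g_v$.
A finite partition of $Z$ refining this cover decomposes $A_Z$ into a finite product, and $t^{g'-g}\otimes t^{1/4}$ vanishes on each factor.
This contradicts \eqref{nonzero}, and the claim follows.

By Lemma \ref{scale}, the point $w$ is $E_{12}$-related to a point of
$$
\Sigma=\{cv\mid v\in Z,\ 1\le c\le1/\delta(v)\}.
$$
Cover $Z$ by finitely many closed sets $Z_i$ on which $g$ varies by at most $\delta_0$.
For each integer $k\ge1$ with $2^{-k}\ge\delta_0$, put
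$$
C_{ik}=\{v\in Z_i\mid\delta(v)\le2^{-k}\},\qquad c_k=\max\{1,2^{k-3}\}.
$$
The set $C_{ik}$ is closed, and $h=4(g+\delta)$ varies on it by at most $2^{2-k}$.
By the choice of $h$, the finite union $T=\bigcup_{i,k}[1,c_k]\cdot C_{ik}$ belongs to $\Psi$.
If $v\in Z_i$ and $2^{-k-1}<\delta(v)\le2^{-k}$, then $v\in C_{ik}$ and $1/\delta(v)<16c_k$.
Thus $\Sigma\subseteq[1,16]\cdot T\subseteq E_{17}T$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Lemmata \ref{nec} and \ref{suff}.
Part (2) follows from Lemmata \ref{refine} and \ref{real}.
\end{proof}

By Theorem \ref{main}, the assignment $\rad X\mapsto[\Phi(X)]$ is an isomorphism of ordered sets onto $\B(R)$.
Remark \ref{basic}(1) now gives the classification.

\begin{cor}\label{class}
The ordered set $\B(R)$ is a bounded distributive lattice, and
$$
I\longmapsto\{X\in\D(R)\mid[\Phi(X)]\in I\}
$$
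is a bijection from the ideals of $\B(R)$ to the radical thick tensor ideals of $\D(R)$.
It identifies $\spc\D(R)$ with the set of prime ideals of $\B(R)$, where the sets $\{I\mid b\notin I\}$ for $b\in\B(R)$ form a basis of closed sets.
Every complex generates the same radical thick tensor ideal as some module.
\end{cor}

The union of the members of $\Phi(X)$ does not determine $\rad X$.

\begin{ex}\label{plane}
Let $R=k[x,y]$ with $k$ an infinite field.
Let $\Psi$ be the family generated by all the segments $[1,c]\cdot v$; it is admissible with $h=0$.
The module $L$ of Lemma \ref{real} satisfies $\bigcup\Phi(L)=\M=\bigcup\Phi(R)$.
We show that $R\notin\gen L$.
Since $\M\in\Phi(R)$, it suffices to show that $\M\notin(E_n\Psi)^n$ for each $n$.

Fix $0<\eta<1/n^2$.
For $a\in k^i$ with $0\le i\le n$, put $y_a=y-a_1x-\dots-a_ix^i$.
Let $w_a$ be the monomial valuation in $x,y_a$ with weights $\eta$ and $(i+1)\eta$, and let $T$ be the set of all the $w_a$.
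For $i<n$ and $f\in R$, one has $w_{(a,b)}(f)=w_a(f)$ for all but finitely many $b\in k$.
So the $n$-th Cantor--Bendixson derivative of the space $T$ is nonempty.

Suppose that $f,g\in R$ satisfy $w(f)\le w(g)$ and $v(f)\ge v(g)$, with at least one inequality strict.
In $A_v\otimes_RA_w$, the element $f$ is then a nilpotent multiple of itself, so it is zero.
If moreover $w(f)<1/n$, we get $(v,w)\notin E_n$.

Now take $a\ne a'$.
We may assume that $a$ is not an initial segment of $a'$.
Let $b$ be the shortest initial segment of $a$ which is not one of $a'$, and let $j$ be its length.
Then $w_a(y_b)>w_a(x^j)=j\eta$, whereas $w_{a'}(y_b)=w_{a'}(x^j)=j\eta$.
By the previous paragraph, $(v,w_a)\in E_n$ forces $v(y_b)>v(x^j)$, while $(cv,w_{a'})\in E_n$ forces $v(y_b)\le v(x^j)$.
So each member of $E_n\Psi$ meets $T$ in a finite set.
By induction on $m$, the $m$-th derivative of $Z\cap T$ is empty for every $Z\in(E_n\Psi)^m$.
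Hence $\M\notin(E_n\Psi)^n$.
\end{ex}

\subsection{Connectedness}

For $X\in\D(R)$ put $\supp X=\{\p\in\spec R\mid X\otimes\kappa(\p)\ne0\}$.
By \cite{N}, this set is empty only for $X=0$, and the localizing subcategories of $\D(R)$ are the subcategories
$$
\mathcal L_W=\{X\mid\supp X\subseteq W\},\qquad W\subseteq\spec R.
$$
Since $\supp(X\otimes Y)=\supp X\cap\supp Y$, they are radical thick tensor ideals.

\begin{thm}\label{conn}
The clopen subsets of $\spc\D(R)$ are exactly the supports of the ideals $\mathcal L_W$.
Hence the space of connected components of $\spc\D(R)$ is the Stone--\v Cech compactification of the discrete set $\spec R$.
In particular, $\spc\D(R)$ is connected if and only if $R$ is artinian and local.
\end{thm}

\begin{proof}
Clopen subsets correspond to complemented elements of the lattice in Remark \ref{basic}(1).
Put $\Gamma_\p=\mathbf R\Gamma_\p(R_\p)$, which has support $\{\p\}$, and put $\Gamma_W=\bigoplus_{\p\in W}\Gamma_\p$.
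The filtration of $R$ by codimension of supports is finite, and its layers are the complexes $\bigoplus_{\operatorname{ht}\p=i}\Gamma_\p$; see \cite[Chapter IV]{Har}.
Thus
\begin{equation}\label{cousin}
R\in\gen{\Gamma_{\spec R}}.
\end{equation}
Since $\Gamma_W\otimes\Gamma_{\spec R\setminus W}=0$, the ideal $\rad{\Gamma_W}$ is complemented.

Conversely, let $\rad X$ be any complemented element, with complement $\rad Y$, and put $W=\supp X$.
Then $W\cap\supp Y=\emptyset$ and $R\in\gen{X\oplus Y}$.
For $X'\in\mathcal L_W$ we get $X'\otimes Y=0$, and hence $X'\in\gen{X'\otimes X}\subseteq\gen X$.
So $\rad X=\mathcal L_W$.

The Boolean algebra of clopen subsets is therefore the power set of $\spec R$.
For a spectral space, the space of connected components is the Stone space of this Boolean algebra.
\end{proof}

\subsection{Noetherianity}

For $\D^-(\fgmod R)$, the analogue of the implication (1)$\Rightarrow$(3) below is a theorem of Matsui \cite{M}.

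\begin{thm}\label{noeth}
The following are equivalent.
\begin{enumerate}[\rm(1)]
\item $\spc\D(R)$ is noetherian.
\item $\spc\D(R)$ is finite.
\item $\spec R$ is finite.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (2) implies (1), and (1) implies (3) by Theorem \ref{conn}.
Assume (3), so that $\dim R\le1$.
By \eqref{cousin}, every $\rad X$ is the join of the ideals $\rad{\Gamma_\p\otimes X}$.
So it suffices to fix $\p$ and show that the complexes $X$ of the form $\Gamma_\p\otimes X'$ give only finitely many classes $[\Phi(X)]$.

Let $\M_\p$ be the set of $v\in\M$ with $\{a\in R\mid v(a)>0\}=\p$.
If $v\notin\M_\p$, then $\Gamma_\p\otimes V_v/(t^2)=0$.
So every member of $\Phi(X)$ is a compact subset of $\M_\p$.
By the Krull--Akizuki theorem, $\M_\p$ consists of the valuation $v_\p$ with $v_\p^{-1}(\infty)=\p$ and finitely many rays $\{cv_i\mid c>0\}$.
For $v\in\M_\p$ we have
$$
A_v\otimes_RA_{v_\p}=(A_v/\p A_v)\otimes_{\kappa(\p)}A_{v_\p}.
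$$
Hence $(v,v_\p)\in E_n$ whenever $v(\p)\ge1/n$, where $v(\p)$ is the least value of $v$ on $\p$.

Suppose that $\Phi(X)\ne\{\emptyset\}$.
Let $J$ be the set of indices $i$ such that $\bigcup\Phi(X)$ contains $cv_i$ for arbitrarily small $c$.
Let $\Psi_J$ be the family generated by $\{v_\p\}$ and the compact segments of the rays indexed by $J$.
Admissibility, applied to single points, shows that these segments lie in $\Phi(X)$.
Also $v_\p$ is $E_n$-related to a point of $\bigcup\Phi(X)$ for some $n$.
So $\Psi_J\preceq\Phi(X)$.

Conversely, choose $n\geq2$ such that $v(\p)\ge1/n$ for all points $v$ of $\bigcup\Phi(X)$ on the rays not indexed by $J$.
The continuous function $v\mapsto v(\p)$ has a positive minimum on each nonempty $Z\in\Phi(X)$.
So $Z$ lies in the union of $E_n\{v_\p\}$ and finitely many segments in $\Psi_J$.
Thus $\Phi(X)\sim\Psi_J$, and there are only finitely many sets $J$.
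\end{proof}

Over a Dedekind domain the lattice can also be computed directly, and the spectrum is that of a ring.

\begin{ex}\label{dedekind}
Let $R$ be a Dedekind domain with fraction field $K\ne R$.
Then every thick tensor ideal of $\D(R)$ is radical, and
$$
\spc\D(R)\cong\spec\Big(K\times\prod_{\m}\widehat{R_\m}\Big),
$$
where $\m$ runs through the maximal ideals.

To see this, let $e_\m(X)\in\mathbb N\cup\{\infty\}$ be the least $j$ such that $\m^j$ kills the cohomology of $\Gamma_\m\otimes X$.
Put $e_0(X)=1$ if $K\otimes X\ne0$, and $e_0(X)=0$ otherwise.
Recall that every complex is the direct sum of its shifted cohomology modules.
If $j\le e_\m(Y)$ is a positive integer, then the cohomology of $Y\otimes R/\m^j$ contains a copy of the self-injective ring $R/\m^j$.
So $R/\m^j$ is a direct summand of a shift of $Y\otimes R/\m^j$, and $e_\m(Y\otimes Y)\ge e_\m(Y)$.
The functions $e_\p$ are subadditive on triangles and do not increase under tensor products.
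Hence $X\in\rad Y$ implies that there is $n$ with $e_\p(X)\le ne_\p(Y)$ for all $\p\in\spec R$.

Conversely, assume these inequalities.
Then $R/\m^j\in\gen Y_n$ for all integers $0\le j\le e_\m(X)$.
Each cohomology module of $\Gamma_\m\otimes X$ is the cokernel of a map between direct sums of such modules, so it is a direct summand of the cone.
Therefore $\Gamma_\m\otimes X\in\gen Y_{2n}$ for all $\m$.
Also $K\otimes X\in\gen Y_1$, and \eqref{cousin} gives $X\in\gen Y$.

All families of values $(e_\p)$ occur.
The resulting lattice is that of the closed sets defined by finitely generated ideals of $K\times\prod_\m\widehat{R_\m}$, and the homeomorphism follows by Stone duality.
\end{ex}

\end{document}
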